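# Decomposing Complete Graphs into Arbitrary Graphs of Bounded Degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wilson's theorem says that $K_n$ decomposes into copies of a fixed graph $H$ whenever $n$ is large and two divisibility conditions hold. For graphs that grow with $n$, the exact decomposition theorems in the literature need structure such as leaves, bare paths or small components.

We determine, for every $\Delta$ and all large $n$, exactly which graphs with maximum degree at most $\Delta$ and at most $n$ vertices decompose $K_n$. The answer depends only on the degree sequence. For an arbitrary list of such graphs, we show that any further obstruction involves only $O(\log n)$ of its members.

As applications we obtain Wilson's theorem with a linear threshold, and the analogue of Ringel's conjecture, for all graphs of bounded degree.

## 1 Introduction, applications, results and proof overview

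### 1.1 Introduction

A graph *decomposes* into $H_1,\dots,H_t$ if its edges can be partitioned into copies of these graphs. If they all equal $H$, we speak of an *$H$-decomposition*. The basic existence result is due to Wilson [19]. Let $\gcd(H)$ be the greatest common divisor of the degrees of $H$. If $n$ is large in terms of $H$, then $K_n$ has an $H$-decomposition exactly when

$$e(H)\ \Big|\ \binom n2\qquad\text{and}\qquad \gcd(H)\mid n-1.\tag{1}$$

Many of the best known decomposition problems concern graphs whose order is comparable to $n$, about which this theorem says nothing. For bounded degree, the approximate problem is solved. Kim, Kühn, Osthus and Tyomkyn [12] showed that any bounded degree graphs with at most $n$ vertices each, and at most $(1-\varepsilon)\binom n2$ edges in total, have edge-disjoint copies in $K_n$.

Exact results have been obtained for one class of graphs at a time. Bryant, Horsley and Pettersson [4] treated cycles. Joos, Kim, Kühn and Osthus [9] proved the tree packing conjecture for bounded degree trees, and the results of [1, 2] cover degenerate graphs when many of them are far from spanning and rich in leaves or bare paths. Glock, Joos, Kim, Kühn and Osthus [7] solved the Oberwolfach problem for large $n$, and Keevash and Staden [10] allowed arbitrary lists of 2-factors. Ehard and Joos [6] treated regular spanning graphs of which many have many small components. A conjecture in [7] concerns all regular spanning graphs of bounded degree. That is the special case of our problem in which the degrees add up correctly however the graphs are placed.

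In this paper we assume nothing except bounded degree. The graphs may be irregular, they may be expanders, and they may have any order up to $n$. Our starting point is the method behind the sparse blow-up lemmas of Allen, Böttcher, Hàn, Kohayakawa and Person [3]. A spanning graph is embedded in a host of polynomially small density by a random greedy algorithm, and a matching of buffer vertices completes the embedding. Although $K_n$ is dense, sparse hosts arise once most of its edges have been used.

**Organisation.** Applications are given in Section 1.2, the main results in Section 1.3 and an overview in Section 1.4. Section 2 collects tools. Section 3 deduces the main theorem from four lemmas, which are proved in Sections 4–6. The applications are proved in Section 7.

**Notational remarks.** We fix $\Delta\ge2$ and take $n$ large. All graphs to be embedded have maximum degree at most $\Delta$. We write $V=V(K_n)$ and call its elements *hosts*. Implicit constants may depend on $\Delta$, and inessential rounding is omitted.

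### 1.2 Applications

Our first application bounds the threshold in Wilson's theorem. The bound is optimal up to the constant.

**Theorem 1.1.** For every $\Delta$ there is $C$ such that the following holds. If $H$ has at least one edge and maximum degree at most $\Delta$, and $n\ge Cv(H)$ satisfies (1), then $K_n$ has an $H$-decomposition.

Ringel conjectured that every tree with $m$ edges decomposes $K_{2m+1}$. This was proved for large $m$ by Montgomery, Pokrovskiy and Sudakov [15] and by Keevash and Staden [11]. For bounded degree, the graph need not be a tree.

**Theorem 1.2.** For every $\Delta$ there is $m_0$ such that every graph with $m\ge m_0$ edges, no isolated vertices and maximum degree at most $\Delta$ decomposes $K_{2m+1}$.

For large odd $n$, the case $r=2$ of the next theorem contains both the cycle decomposition theorem of [4] and the Oberwolfach problem.

**Theorem 1.3.** For every $r\ge1$ and all large $n$ with $r\mid n-1$, the graph $K_n$ decomposes into any list of $r$-regular graphs which have at most $n$ vertices each and $\binom n2$ edges in total.

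### 1.3 Statements of the results

#### One graph

Conditions (1) do not suffice for large $H$. Suppose that $4\mid n$ and that $H$ has one vertex of degree 1, one of degree 3 and $n-2$ of degree 4. Then (1) holds. But each host needs a vertex of odd degree, and the $n/4$ copies of $H$ supply only $n/2$ of these. We show that counting degrees reveals every obstruction.

**Theorem 1.4 (Decompositions into one graph).** For every $\Delta$ there is $n_0$ such that the following holds for $n\ge n_0$. Let $H$ have at most $n$ vertices, at least one edge and maximum degree at most $\Delta$. Pad its degree sequence with zeros to length $n$. Then $K_n$ has an $H$-decomposition if and only if $t=\binom n2/e(H)$ is an integer and the entries of $t$ copies of this sequence can be split into $n$ groups of $t$ numbers, each with sum $n-1$.

#### Lists of graphs

From now on, every graph in a list has at least one edge and is padded with isolated vertices to have exactly $n$ vertices.

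**Definition 1.5 (Balanced placement).** A *placement* of $H_1,\dots,H_t$ consists of bijections $\varphi_i\colon V(H_i)\to V$. Its *degree sum* at $v\in V$ is $\sum_i\deg_{H_i}(\varphi_i^{-1}(v))$. It is *balanced* if every degree sum equals $n-1$.

A balanced placement does not always lead to a decomposition. For odd $n$, take $(n-1)/2$ graphs in which all degrees are 2, except that $H_1$ has two adjacent vertices of degree 3 and $H_2$ has two adjacent vertices of degree 1. Balanced placements exist, but each puts the two exceptional edges on the same pair of hosts. Our main theorem confines such obstructions to a few graphs.

**Theorem 1.6 (Decompositions into a list).** For every $\Delta$ there is $C$ such that the following holds for $n\ge C$. Every list $\mathcal H$ of $n$-vertex graphs with maximum degree at most $\Delta$ has a sublist $\mathcal S$ of at most $C\log n$ graphs for which the following are equivalent.

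(a) $K_n$ decomposes into $\mathcal H$.

(b) $\mathcal H$ has a balanced placement in which the graphs of $\mathcal S$ are edge-disjoint.

If every graph in $\mathcal H$ occurs at least $C$ times, then $\mathcal S$ can be taken empty.

### 1.4 Proof overview

We first measure how the degree of each vertex deviates from the most frequent degree in its graph. Vertices whose deviation occurs rarely in the list are called *tokens*. We place them at the outset, guided by the balanced placement. The degree sums are then correct modulo the remaining deviations.

Next we set aside a sparse random *reserve* and embed a few graphs in such a way that some of their vertices can be permuted later. Some of these permutations correct the degree sums. The others allow these graphs to cover any subgraph of the reserve with the right degrees. The use of a sparse reserve with an efficient absorber follows the refined absorption of Delcourt and Postle [5].

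We then embed almost all other graphs at random. As in [3, 13], a random greedy algorithm is followed by a matching of buffer vertices. As in [3], every host remains a candidate for many buffer vertices, and Hall's condition follows from the absence of dense spots. We embed in rounds of matchings, an idea of Rödl and Ruciński [16].

The absorber disturbs the host graph by much more than the reserve can repair. We therefore steer each random embedding so that all edges are used with nearly the same probability. This plays the role of regularity boosting in [8]. The last graphs cover the few edges left outside the reserve, and the absorber covers the rest.

## 2 Tools and setup

### 2.1 Tools

An event holds *with overwhelming probability* if it fails with probability $n^{-\omega(1)}$. We use the Chernoff–Hoeffding bounds, including the hypergeometric version, and Azuma's inequality. We also use two standard facts about nonnegative edge weights on a bipartite graph.

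- If the weights sum to 1 at each vertex of one side and to at most 1 at each vertex of the other, they are the edge probabilities of a random matching.
- Weights in $[0,1]$ with integer sums at all vertices can be replaced by weights in $\{0,1\}$ with the same sums.

We identify graphs with the indicator vectors of their edges. A vector indexed by pairs of hosts is *neutral* if its entries sum to zero at every host.

The first lemma is the exchange argument of Sauer and Spencer [17].

**Lemma 2.1 (Swapping lemma).** Let $\varphi\colon V(F)\to V$ be a bijection, and let $\Gamma$ be a graph on $V$ with maximum degree at most $\ell$, where $\ell\ge1$. Let $U_1,U_2,\dots\subseteq V(F)$ be disjoint sets of size at least $4\Delta\ell$. We can permute the images within each $U_i$ so that no edge of $F$ meeting $\bigcup U_i$ is mapped into $\Gamma$.

*Proof.* Minimise the number of such edges mapped into $\Gamma$, and suppose that one contains $x\in U_i$. We seek $y\in U_i\setminus N[x]$ such that $\Gamma$ has no edge from $\varphi(y)$ to $\varphi(N(x))$ and none from $\varphi(x)$ to $\varphi(N(y))$. At most $2\Delta\ell+\Delta+1$ vertices are excluded. Exchanging the images of $x$ and $y$ contradicts minimality. ∎

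**Lemma 2.2 (Placing new vertices).** Let $1\le K=o(n)$, and let $T$ be a graph on $V\cup V'$ in which every edge meets $V'$. Suppose that $|V'|=O(Kn)$, and that degrees are $O(1)$ in $V'$ and $O(K)$ in $V$. Let each vertex of $V'$ be in conflict with $O(1)$ other vertices, and let $\Gamma$ be a graph on $V$ with maximum degree $o(n)$. Then there is a map $V\cup V'\to V$ which fixes $V$, has fibres of size $O(K)$, separates conflicting vertices, and sends the edges of $T$ to distinct edges of $K_n-\Gamma$.

*Proof.* Add conflicts between vertices that are adjacent or have a common neighbour in $V'$. Place the vertices of $V'$ greedily, allowing $\lceil2|V'|/n\rceil$ on each host. At each step at most $n/2$ hosts are full. Conflicts, $\Gamma$ and the edges already used exclude $o(n)$ more. ∎

**Lemma 2.3 (Montgomery [14]).** For every sufficiently large $h$ divisible by 3, there is a bipartite graph with maximum degree at most 100 and classes $I$ and $Y\,\dot\cup\,Z$, where $|I|=h$ and $|Y|=|Z|=2h/3$, with the following property. For every $Z'\subseteq Z$ of size $h/3$, there is a perfect matching between $I$ and $Y\cup Z'$.

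### 2.2 Gates and frames

A *gate* of size $k$ consists of distinct vertices $v_1,\dots,v_k$, its *inputs*, and a list $a_1,\dots,a_k$ of *outputs*. Outputs may repeat, but no output is an input. Each permutation $\pi$ of $[k]$ gives a *state*, namely the edge set $\{v_{\pi(l)}a_l:l\in[k]\}$.

For $r\ge1$, the *$r$-grid* of the gate has a new vertex, called a *point*, for each element of $\mathbb Z_{kr}\times[r]$ other than $(0,1)$. For $j\in\mathbb Z_{kr}$ and $l\in[k]$, define the *line*

$$\Lambda(j,l)=\{(j+ls,s):s\in[r]\},$$

with $(0,1)$ replaced by $a_l$ if it occurs. We have $(l-l')s\not\equiv0\pmod{kr}$ whenever $l\ne l'$ and $0<|s|\le r$. Hence the following hold.

- **(GR1)** For fixed $l$, the lines $\Lambda(j,l)$ partition the set consisting of all points and $a_l$.
- **(GR2)** For fixed $j$, the lines $\Lambda(j,l)$ are disjoint.
- **(GR3)** Any two lines share at most one vertex.

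The *frame* of the gate is obtained by joining every point to every input and making every line a clique.

**Fact 2.4 (Operating a gate).** For each $j\in\mathbb Z_{kr}$, let $F_j$ be a graph with vertices $x_{j,1},\dots,x_{j,k}$ of degree $r$ at pairwise distance at least 4. Map $N(x_{j,l})$ bijectively onto $\Lambda(j,l)$, and map $x_{j,l}$ to $v_{\pi(l)}$. Then the images of the graphs $F_j[N[x_{j,l}]]$ are edge-disjoint. Their union is the state given by $\pi$, together with a subgraph of the frame that does not depend on $\pi$.

*Proof.* By (GR2) the map is injective on each $F_j$. By (GR3) the edges inside different neighbourhoods are distinct. By (GR1) the input $v_{\pi(l)}$ is joined exactly once to every point and to $a_l$. ∎

## 3 Main lemmas and the proof of the decomposition theorem

### 3.1 Main lemmas

The *base degree* of a graph is its most frequent degree, the smallest in case of a tie. The *value* of a vertex is its degree minus the base degree of its graph.

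To *merge* two graphs with fewer than $n/2$ non-isolated vertices in total is to replace them by the disjoint union of their non-isolated parts, padded to $n$ vertices. This preserves all nonzero values. A decomposition into the merged list gives one into the original list.

**Lemma 3.1 (Token lemma).** There are $\beta>0$ and $C$, depending only on $\Delta$, such that the following holds for every $c\in(0,1)$ and all large $n$. Let $\mathcal H$ be a list with $\binom n2$ edges. Declare some nonzero values in $[-\Delta,\Delta]$ *scarce*, and suppose that there are at most $2\Delta n^{2-c}$ vertices with scarce values, called *tokens*. Let $g$ be the greatest common divisor of the other nonzero values, with $g=0$ if there are none.

Then there is a sublist $\mathcal S$ of size at most $C\log n$, empty if every graph occurs at least $C$ times, with the following property. If Theorem 1.6(b) holds, then after some merging there are sets $P_i\subseteq V(H_i)$ and injections $\psi_i\colon P_i\to V$ such that the following hold.

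- **(TOK1)** The graphs $\psi_i(H_i[P_i])$ are edge-disjoint.
- **(TOK2)** Every host lies in at most $n^{1-c/3}$ of the sets $\psi_i(P_i)$.
- **(TOK3)** Either $P_i=V(H_i)$, or $P_i$ is the set of tokens of $H_i$, with $|P_i|\le n^{1-c/3}$ and $e(H_i)\ge\beta n$.
- **(TOK4)** In every placement extending the $\psi_i$, all degree sums lie in $n-1+g\mathbb Z$.

Put $D=6\Delta$. A graph $G$ on $V$ is *$(\varepsilon,p)$-typical* if every set $S$ of at most $D$ hosts has a common neighbourhood $N^*(S)$ of size $(1\pm\varepsilon)p^{|S|}n$. Given $P\subseteq V(F)$ and an injection $\psi\colon P\to V$, an *extension into $G$* is a bijection $V(F)\to V$ which extends $\psi$ and maps every edge not contained in $P$ to an edge of $G$. We say that these edges of $G$ are *used*.

**Lemma 3.2 (Embedding lemma).** For every $\beta>0$ there is $\varepsilon>0$ such that the following holds for all $\tau\in(0,1/100]$ and all large $n$. Let $G$ be $(\varepsilon,p)$-typical, where $p\le1$ and $p^{2D}\ge n^{-\tau}$. Let $F$ be an $n$-vertex graph and $\psi\colon P\to V$ an injection.

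(a) If $|P|\le\varepsilon p^{2D}n$, then $\psi$ has an extension into $G$.

(b) Suppose that $|P|\le n^{1-4\tau}$, that $e(F)\ge\beta n$, and that the degrees of $G$ differ by at most $n^{1-2\tau}$. Then there is a random extension $\varphi$ into $G$ with the following properties.

- **(EMB1)** Each edge of $G-\psi(P)$ is used with probability $(1\pm n^{-\tau})e(F)/e(G)$.
- **(EMB2)** Each other edge is used with probability at most $n^{\tau/2-1}$.
- **(EMB3)** Any two hosts have, in expectation, at most $n^{-1/4}$ common neighbours in $\varphi(F-P)$.

Repeated use of part (b) gives an approximate decomposition with a polynomially small remainder.

**Lemma 3.3 (Packing lemma).** Let $\beta,\varepsilon,\tau$ be as above and $n$ be large, and let $\gamma<1/2$ satisfy $\gamma^{2D}\ge n^{-\tau/2}$. Let $G_0$ be $(\varepsilon/2,1)$-typical, with degrees differing by at most $n^{1-3\tau}$. Let $F_1,\dots,F_s$ have at least $\beta n$ edges each, with

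$$(1-\gamma)e(G_0)-\Delta n\le\sum_i e(F_i)\le(1-\gamma)e(G_0).$$

Let $\psi_i\colon P_i\to V$ be injections with $|P_i|\le n^{1-4\tau}$, such that each host lies in at most $n^{1-4\tau}$ of their images. Then the $\psi_i$ have extensions into $G_0$ which use disjoint edge sets and leave unused a graph of maximum degree at most $2\gamma n$.

The last lemma describes the absorber.

**Lemma 3.4 (Network lemma).** Let $L_0\subseteq R$ be graphs on $V$ with maximum degree at most $K$, where $K\ge\sqrt n$. There are a set $V'$ of $O(nK\log^4n)$ new vertices, a graph $A$ on $V\cup V'$ with no edge inside $V$, and a list of gates of size at most 101 on $V\cup V'$, such that the following hold.

- **(NET1)** Each vertex of $V'$ lies in $O(1)$ gates and edges of $A$. Each vertex of $V$ lies in $O(K\log^4n)$.
- **(NET2)** If $L\subseteq R$ has the same degree as $L_0$ at every host, then $A\cup L$ is an edge-disjoint union of one state of each gate.

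### 3.2 Proof of Theorem 1.6

Clearly (a) implies (b). Both fail unless $\mathcal H$ has $\binom n2$ edges, so assume that it does.

**Tokens.** Let $k=20\Delta^2$ and $J=(2\Delta+1)k+1$, and choose

$$0<c_1\ll c_2\ll\dots\ll c_J\ll1/\Delta.$$

For each of the $2\Delta$ nonzero values $a$, let $T_a$ be the number of vertices with value $a$. There is $j\le J-k$ such that no $T_a$ lies in $(n^{2-c_{j+k}},n^{2-c_j}]$. Call $a$ *abundant* if $T_a>n^{2-c_j}$, and scarce otherwise.

Lemma 3.1 with $c=c_{j+k}$ gives $\mathcal S$. Assume (b), and take the merged list and the maps $\psi_i$ from that lemma. Let $\varepsilon$ be given by Lemma 3.2.

**The absorbing graphs.** Call $H_i$ *ordinary* if $P_i\ne V(H_i)$. By (TOK2) and (TOK3), there are $\Theta(n)$ ordinary graphs and at most $n^{1-c/3}$ others. By averaging we find the following families of ordinary graphs.

- A family $\mathcal F_0$ of $\Omega(n)$ graphs, each with $\Omega(n)$ vertices of degree $r$, for one fixed $r\ge1$.
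- For each abundant $a$, a family $\mathcal F_a$ of $\Omega(n^{1-c_j})$ graphs with a common base degree $b_a$, each with $\Omega(n^{1-c_j})$ vertices of degree $b_a+a$.

There are at most $2\Delta+1$ families, and each graph has at most $\Delta+1$ degree classes. Since $k-2>2(\Delta+1)(2\Delta+1)$, some $l\in[j+1,j+k-2]$ has the following property. At least half of the graphs in each family have no degree class with size in $(n^{1-c_{l+1}},n^{1-c_l}]$.

Set $\rho=c_l$ and $\tau=c_{l+1}/6$. Choose $\rho\ll\rho_1\ll\rho_2\ll\rho_3\ll\tau$, and put

$$q=n^{-\rho_1},\qquad\sigma=n^{-\rho_2},\qquad\gamma=n^{-\rho_3}.$$

Shrink the families to disjoint families of $n^{1-2\rho}$ such graphs each, and call their members *absorbing*. Every degree class of an absorbing graph is either *small*, with at most $n^{1-6\tau}$ vertices, or *large*, with more than $n^{1-\rho}$. Its tokens lie in small classes.

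Place the remaining vertices of these small classes greedily, at most $n^{1-6\tau}$ on each host, keeping each map injective and preserving (TOK1). Only $o(n)$ hosts are excluded at each step. Let $Y$ be the graph of all edges placed so far. Each host now carries $O(n^{1-6\tau})$ placed vertices, so $\Delta(Y)=O(n^{1-6\tau})$.

**The reserve, switches and gates.** Let $R$ contain each edge of $K_n-Y$ independently with probability $q$. Let $M$ contain each edge of $R$ independently with probability $\sigma/q$. Fix an outcome in which $R$ is $(\varepsilon/2,q)$-typical and all degrees of $M$ are $\sigma n\pm n^{1-5\tau}$.

For an abundant value $a$, an *$a$-switch* from a host $u$ to a host $v$ consists of cliques $T,T'$ on new vertices, of sizes $b_a+a$ and $b_a$, both joined completely to $u$ and $v$. Its *initial edges* join $u$ to $T$ and $v$ to $T'$. Its *alternative edges* join $v$ to $T$ and $u$ to $T'$.

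Fix a bounded degree expander on $V$, in which $\Omega(s)$ edges leave every set of $s\le n/2$ hosts. For each abundant $a$ and each ordered adjacent pair, create $C'qn$ $a$-switches, where $C'$ is a large constant. Place them by Lemma 2.2, injectively on each switch and avoiding $Y\cup R$. Let $E_0$ and $E_1$ be the sets of initial and alternative edges.

Apply Lemma 3.4, with $K=O(qn)$, to

$$R^+=R\cup E_0\cup E_1\qquad\text{and}\qquad L_0=(R-M)\cup E_1.$$

Give each gate its own $r$-grid and frame. By Lemma 2.2, place $A$ and the frames in $K_n$, injectively on each gate together with its grid, and avoiding $Y$, $R$ and the switches.

**Embedding the absorbing graphs.** In each graph of $\mathcal F_0$ choose $n^{1-\rho}$ *centres* of degree $r$. In each graph of $\mathcal F_a$ choose $n^{1-\rho}$ centres of degree $b_a+a$ and as many of degree $b_a$. By greedy selection and the pigeonhole principle we may assume the following within each graph. The centres are at distance at least 4 from one another and from the placed vertices, and centres of equal degree have the same multiset of neighbour degrees.

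Each gate creates one *task* for each of the graphs in Fact 2.4. The task is to put centres of a graph in $\mathcal F_0$ on the inputs and their neighbourhoods on the corresponding lines. We use the states that (NET2) provides for $L_0$. Each $a$-switch creates one task for a graph in $\mathcal F_a$. This is to put two centres on $u,v$ and their neighbourhoods on $T,T'$. For each task and each graph of the relevant family, fix which degree this requires on each of the $O(1)$ hosts involved. These degrees all belong to large classes.

Complete the placement of each absorbing graph independently and uniformly at random. A graph *fits* a task if it has the required degrees on the hosts of the task. This has probability at least $n^{-O(\rho)}$, except for the $O(n^{1-6\tau})$ graphs which already occupied one of these hosts. By the Chernoff–Hoeffding bounds we may fix an outcome in which

- every task is fitted by at least $n^{1-O(\rho)}$ graphs of its family, and
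- the degree sums of the absorbing graphs at different hosts differ by at most $n^{1-5\tau}$.

Each host lies in $O(qn\log^4n)$ tasks. We assign the tasks greedily to graphs that fit them, so that each graph receives at most $n^{1-2\rho}$ tasks, on disjoint sets of hosts. This succeeds because only $O(qn^{1+2\rho}\log^4n)$ graphs are excluded at each step, and $\rho\ll\rho_1$.

Carry out the tasks by permuting images within degree classes. Then apply Lemma 2.1 to each absorbing graph in turn, taking as the sets $U_i$ its large classes without the vertices involved in tasks. We avoid $Y$, $R$, $A$, the switches, the frames and the previously treated graphs. Together these have maximum degree $O(n^{1-2\rho})$, so the lemma applies. Neither operation changes any degree sum.

By Fact 2.4 and (NET2), the absorbing graphs are now edge-disjoint. Their union $U$ contains $A\cup L_0\cup E_0$ and is disjoint from $M$.

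**Embedding the other graphs.** Let $G_0=K_n-(Y\cup U\cup M)$. This graph is disjoint from $R$ and $(\varepsilon/2,1)$-typical, and its degrees differ by at most $n^{1-3\tau}$.

The remaining ordinary graphs have exactly $e(G_0)+e(M)$ unplaced edges and $O(n^{2-6\tau})$ placed edges. Choose a subfamily whose total size is as required in Lemma 3.3, and apply that lemma. It leaves a graph $G_*\subseteq G_0$ of maximum degree at most $2\gamma n$. The graphs still to be embedded have between $e(M)$ and $\sigma n^2$ edges in total, so there are $\Theta(\sigma n)$ of them.

Assign the edges of $G_*$ greedily to these graphs, so that each receives a matching of at most $q^{3D}n$ edges avoiding the hosts it already occupies. For each edge, the number of excluded graphs is $O(n^{1-6\tau}+\gamma q^{-3D}n)=o(\sigma n)$.

In each of these graphs, choose an induced matching at distance at least 2 from the placed vertices, and map it onto the assigned edges. Extend these maps one at a time, by Lemma 3.2(a), into the unused part of $R$. That part remains $(\varepsilon,q)$-typical, because only $O(\sigma n)$ edges are removed at each host. Let $L$ be the part of $R$ left unused by these graphs.

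**Absorption.** All graphs are now placed, and as vectors they sum to $K_n-L+(R-M)$. Put

$$z(v)=\deg_L(v)-\deg_{R-M}(v).$$

Then $|z(v)|\le2qn$. Counting edges gives $\sum_vz(v)=0$, and (TOK4) gives $z(v)\in g\mathbb Z$.

*Flipping* an $a$-switch from $u$ to $v$ means exchanging the images of its two centres. This replaces its initial edges by its alternative edges, and moves $a$ units of degree sum from $u$ to $v$.

If $g=0$, then $z=0$ and we flip nothing. Otherwise write $g=\sum_a\lambda_aa$, where $a$ runs over the abundant values and the $\lambda_a$ are bounded integers. Each vector $\lambda_az/g$ is integral, has sum zero and has entries $O(qn)$. By the max-flow min-cut theorem, it is the net inflow of an integer flow on the expander with at most $C'qn$ units on each edge. Flip $a$-switches according to this flow, for each $a$. The degree sum at each host $v$ increases by $z(v)$.

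Let $E$ be the set of switch edges now used by the centres of the switches, and put $L'=L\cup((E_0\cup E_1)-E)$. Then $L'\subseteq R^+$, and

$$\deg_{L'}(v)=\deg_L(v)+\deg_{E_1}(v)-z(v)=\deg_{L_0}(v).$$

By (NET2) and Fact 2.4, we can permute the centres in the gates so that the states cover $A\cup L'$ instead of $A\cup L_0$. The absorbing graphs then decompose $(U-(R-M))\cup L$. Hence every edge of $K_n$ is covered exactly once. ∎

## 4 Proof of the token lemma

We first spread the tokens evenly over the hosts. We then place them again, keeping the number of tokens of each kind on each host and removing all overlaps.

Choose $\alpha\ll1/\Delta$ with $1/\alpha$ an integer, and put $\beta=\alpha^2/4$. Let $m_a(i)$ be the number of tokens of value $a$ in $H_i$. The *shape* of $H_i$ is the vector $(\lfloor m_a(i)/(\alpha^2n)\rfloor)_a$. The *kind* of a token is its value together with the shape of its graph. A token of value $a$ in $H_i$ is *heavy* if $m_a(i)\ge\alpha n$, and *light* otherwise. This depends only on its kind.

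The number $k_0$ of possible kinds depends only on $\Delta$. Choose constants $k_0\ll C_0\ll C_1\ll C$.

**Choosing $\mathcal S$.** Start with $\mathcal S$ empty, and let $N_\kappa$ denote the current number of tokens of kind $\kappa$ outside $\mathcal S$. Apply the following rules for as long as possible.

1. If a graph outside $\mathcal S$ has more than $N_\kappa/C_1$ tokens of kind $\kappa$, add it to $\mathcal S$.
2. If $0<N_\kappa<C_1|\mathcal S|$, add to $\mathcal S$ all graphs containing a token of kind $\kappa$.

The first rule multiplies some $N_\kappa$ by at most $1-1/C_1$, so it is used $O(\log n)$ times. The second is used at most $k_0$ times and multiplies $|\mathcal S|$ by at most $C_1+1$. Hence $|\mathcal S|\le C\log n$. If every graph occurs at least $C$ times, neither rule applies.

At the end, every nonzero $N_\kappa$ is at least $C_1\max(1,|\mathcal S|)$. For a placement, let $n_\kappa(v)$ count the tokens of kind $\kappa$ from outside $\mathcal S$ that lie on $v$.

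**Claim 4.1.** There is a balanced placement in which the graphs of $\mathcal S$ are edge-disjoint and $n_\kappa(v)=N_\kappa/n\pm C_0$ for all $\kappa$ and $v$.

*Proof.* Write $\mathbf n(v)=(n_\kappa(v))_\kappa$. Among the placements as in Theorem 1.6(b), minimise $\sum_v\|\mathbf n(v)\|_2^2$. Let $Y_0$ be the union of the placed graphs of $\mathcal S$, and let $u,v$ have distance at least 3 in $Y_0$.

Let $d_i$ be the degree of $H_i$ at $u$ minus its degree at $v$. These integers lie in $[-\Delta,\Delta]$ and sum to zero. They can be ordered so that all partial sums lie in $(-\Delta,\Delta]$, and hence some nonempty set of at most $2\Delta$ of them sums to zero. Repeating this, we partition the list into groups of at most $2\Delta$ graphs, each with $\sum d_i=0$.

Exchanging $u$ and $v$ in all graphs of a group preserves the degree sums. Doing this for any collection of groups keeps $\mathcal S$ edge-disjoint, by the choice of $u$ and $v$. An exchange preserves $\mathbf n(u)+\mathbf n(v)$ and negates the contribution of the group to $\mathbf n(u)-\mathbf n(v)$.

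There are only boundedly many possible contributions, and equal ones can be cancelled in pairs. So we can make $\|\mathbf n(u)-\mathbf n(v)\|_2\le C_0/2$. By minimality and the parallelogram law, this inequality already holds. Since $\Delta(Y_0)=O(\log n)$, any two hosts are at distance at least 3 from a common third host. The claim follows. ∎

We keep the graphs of $\mathcal S$, with union $Y_0$, in this position. We shall place the other tokens so that each $v$ again receives exactly $n_\kappa(v)$ tokens of kind $\kappa$. A degree sum equals the sum of all base degrees plus the sum of the values on the host. Non-tokens have values in $g\mathbb Z$, so (TOK4) will follow.

**Merging.** Call a graph outside $\mathcal S$ *tiny* if it has fewer than $\beta n$ edges. As long as there are two tiny graphs, each with at most $N_\kappa/C_1$ tokens of every kind $\kappa$, merge them. All graphs involved have fewer than $\alpha^2n$ non-isolated vertices, so no kind changes. At the end, every graph outside $\mathcal S$ has at most $2N_\kappa/C_1$ tokens of kind $\kappa$, and at most $k_0C_1+1$ tiny graphs remain.

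**Claim 4.2.** The light tokens outside $\mathcal S$ can be placed with the prescribed counts, injectively in each graph, so that the edges between them are distinct and avoid $Y_0$.

*Proof.* We treat the light kinds in increasing order of $N_\kappa$. Suppose that the earlier kinds have been placed as required, and let $N=N_\kappa>0$.

A *collision* is a pair of tokens from one graph on one host. An *overlap* is a pair of edges, each joining placed tokens or belonging to $Y_0$, which lie on the same pair of hosts. Place kind $\kappa$ with the prescribed counts, minimising first the number of collisions and then the number of overlaps.

Put $\ell=N/n+C_0$ and $m=\min(\alpha n,2N/C_1)$. For every kind placed so far, a host carries at most $\ell$ tokens and a graph contains at most $m$. Let $\Gamma$ consist of $Y_0$ and the images of the edges between placed tokens. Its maximum degree is at most $\Delta(k_0\ell+|\mathcal S|)$.

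If there is a collision, let $x$ be a token of kind $\kappa$ involved in one. Otherwise, if there is an overlap, let $x$ be a token of kind $\kappa$ involved in one. Say that $x$ belongs to $H$ and lies on $u$. We seek a token $y$ of kind $\kappa$, in a graph $H'$ and on a host $v$, such that

1. $H'$ has no placed token on $u$, and $H$ has none on $v$;
2. no placed neighbour of $x$ lies in $N_\Gamma(v)$, and no placed neighbour of $y$ lies in $N_\Gamma(u)$.

Only $2\Delta$ kinds belong to the shape of $H$. So the first condition excludes at most

$$4\Delta\ell m\le4\Delta(\alpha+2C_0/C_1)N<N/2$$

tokens. The second excludes at most $2\Delta^2k_0\ell(k_0\ell+|\mathcal S|)$. This is less than $N/2$, since $C_1\max(1,|\mathcal S|)\le N\le2\Delta n^{2-c}$ and $|\mathcal S|=O(\log n)$.

Hence $y$ exists. Exchanging the hosts of $x$ and $y$ removes the collisions involving $x$ and creates none. If there were no collisions, it removes the overlaps involving $x$ and creates none. Either outcome contradicts minimality. ∎

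**Claim 4.3.** The heavy tokens outside $\mathcal S$ can be added with the prescribed counts, keeping the placement of each graph injective.

*Proof.* Fix a shape with heavy values that occurs in $h>0$ graphs outside $\mathcal S$. These graphs were not merged, so $h\ge C_1$. Form a table with a row for each of them and a column for each host. Call a cell *blocked* if it holds a light token. By Claim 4.1, only an $O(\alpha)$ fraction of each row and column is blocked. In this proof, implicit constants do not depend on $\alpha$.

For a heavy value $a$, let $p_a=\alpha^2\lfloor m_a(i)/(\alpha^2n)\rfloor\ge\alpha$, which is the same for all rows. We need $(1\pm2\alpha)p_an$ tokens of value $a$ in each row and $(1\pm2\alpha)p_ah$ in each column. There are at most $\Delta$ heavy values, and $\sum_ap_a\le1-1/(\Delta+1)$ by the definition of the base degree.

Put $Q=3\Delta(\Delta+1)$. We can then choose disjoint intervals $W_a\subseteq\mathbb Z_Q$ of sizes $\lceil p_aQ\rceil+2$. Split the rows, and also the columns, into $Q$ nearly equal groups indexed by $\mathbb Z_Q$. The *window* of $a$ is the set of unblocked cells for which the row index minus the column index lies in $W_a$. The windows are disjoint, so we may treat each value separately.

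Give each cell of the window the weight $\theta=p_aQ/|W_a|\in[p_a,1-2/Q]$. The sums in row $i$ and column $v$ fall short of their targets by amounts $e_i=O(\alpha p_an)$ and $e'_v=O(\alpha p_ah)$, of either sign. Both lists of errors have the same total $e$. The numbers

$$x_{iv}=\frac{e_i}n+\frac{e'_v}h-\frac e{hn}=O(\alpha p_a)$$

have exactly these errors as their row and column sums.

View the window as a bipartite graph. The corresponding graph on the groups is connected, because $W_a$ contains two consecutive residues. For each $(i,v)$, fix a walk of bounded length at least 3 from the group of $i$ to the group of $v$. Take a uniformly random walk from $i$ to $v$ in the window that follows it, and alternately add and subtract $x_{iv}$ along this walk.

Taking expectations and summing over $(i,v)$ corrects every row and column sum. Since few cells are blocked in each row and column, a given cell is traversed $O(1)$ times in expectation by all these walks together. Its final weight is therefore $\theta\pm O(\alpha p_a)\in[0,1]$. Rounding to $\{0,1\}$ with the same sums proves the claim. ∎

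It remains to place completely the graphs outside $\mathcal S$ that are tiny or have more than $n^{1-c/3}$ tokens. There are $O(n^{1-2c/3})$ of these, and they include all graphs outside $\mathcal S$ with heavy tokens.

For each in turn, complete its placement arbitrarily. Apply Lemma 2.1 to its heavy degree classes and its set of non-tokens, avoiding $Y_0$, the edges between light tokens and the graphs completed earlier. These sets have linear size, while the graph to be avoided has maximum degree $O(n^{1-2c/3})$. The counts $n_\kappa(v)$ are unchanged.

For all other graphs outside $\mathcal S$, let $P_i$ be the set of tokens. Then (TOK1)–(TOK4) hold. ∎

## 5 Proofs of the embedding and packing lemmas

We prove both parts of Lemma 3.2 with one algorithm. Choose

$$\varepsilon\ll\eta\ll\mu\ll\delta\ll\zeta\ll\beta,1/\Delta.$$

In this section, implicit constants may depend on $\Delta,\beta,\zeta$ only. Write $G'=G-\psi(P)$.

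### 5.1 The random greedy algorithm

**The partition of $F$.** We divide $V(F)\setminus P$ into *colours*. For (a) there is one colour. For (b), each degree class with at least $n^{1-2\tau}$ vertices outside $P$ forms a colour, and the remaining vertices are added to the largest colour. In both cases the size $n_c$ of each colour $c$ satisfies $n_c\ge n^{0.98}$ and $|P|\le2\varepsilon p^{2D}n_c$.

In each colour choose a *buffer* $B_c$ of $N_c=\lceil\mu n_c\rceil$ vertices, all with the degree that is most frequent in that colour. Let $B=\bigcup B_c$. For (b), also choose a set $Z$ of $\zeta n$ *steering vertices* of one degree $r\ge1$. For (a), let $Z=\emptyset$. Choosing greedily, with the colours in increasing order of size and $Z$ last, we ensure that the vertices of $B\cup Z$ are at distance at least 5 from one another and from $P$.

The vertices outside $P$ form five *layers*, in this order:

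$$N(Z),\qquad N(P)\setminus P,\qquad\text{all other vertices outside }Z\cup B,\qquad Z,\qquad B.$$

Put $m=\lceil n^{1/3}\rceil$. If a layer meets a colour in $s$ vertices, distribute these among $\lceil s/m+\sqrt n\rceil$ *blocks* of size at most $m$. We require that vertices in one block have distance at least 4, and that at most one edge joins any two blocks. This can be done greedily, since at each step at most $s/m$ blocks are full and $O(m)$ are forbidden.

Order the blocks $X_1,X_2,\dots$ according to their layers. Let $N^-(x)$ be the set of neighbours of $x$ which lie in $P$ or in earlier blocks.

**The partition of $G$.** Each block $X_j$ outside $B$ receives a set $V_j$ of hosts. Its size is $\lceil2p^{-\Delta}m\rceil$ in the second layer and $\lceil(1+\eta)m\rceil$ otherwise. Each colour also receives a set $V_c^{\rm buf}$, whose size is chosen so that the colour has exactly $n_c$ hosts. Thus

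$$N_c-2\eta n_c\le|V_c^{\rm buf}|\le N_c.$$

Choose this partition of $V(G')$ uniformly at random. With overwhelming probability, every part $V_*$ satisfies

$$|N^*(S)\cap V_*|=(1\pm4\varepsilon)p^{|S|}|V_*|\qquad\text{for all }S\subseteq V\text{ with }|S|\le D.\tag{2}$$

We condition on this event.

**The rounds.** We embed the blocks outside $B$ in order. For $x\in X_j$, the *candidate set* is $C(x)=N^*(\varphi(N^-(x)))\cap V_j$. Put $w(x,v)=1/|C(x)|$ for $v\in C(x)$, and $w(x,v)=0$ otherwise. The *load* of $v\in V_j$ is $\sum_{x\in X_j}w(x,v)$.

If all loads are at most 1, embed $X_j$ by a random matching with edge probabilities $w$. Otherwise the algorithm *fails*. For the analysis we let it continue, choosing the images in this round independently according to $w$.

In the rounds for $Z$ we shall modify $w$ in Section 5.2. The modification preserves the sum at every vertex and host, and changes each weight by at most half. No later vertex has a neighbour in $Z$, so this affects nothing in the present subsection.

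Let $x\notin P\cup Z\cup B$. Conditional on all earlier rounds, $\varphi(x)$ is uniform on $C(x)$. If $S$ consists of at most two hosts outside $\varphi(N^-(x))$, then (2) gives

$$\mathbb P\big(\varphi(x)\in N^*(S)\mid\text{earlier rounds}\big)=(1\pm O(\varepsilon))p^{|S|}.\tag{3}$$

**Claim 5.1.** With overwhelming probability, the following holds for every block $X_j$ outside the second layer, and every host $v\in V(G')$ not used in the preceding rounds:

$$\sum_{x\in X_j}p^{-|N^-(x)|}\,\mathbf 1\big[\varphi(N^-(x))\subseteq N_G(v)\big]=|X_j|\pm\eta m/2.$$

*Proof.* The sets $N^-(x)$ with $x\in X_j$ are disjoint, and all their elements lie in different blocks. When such an element is embedded, record whether it lands in $N_G(v)$. If $v$ has already been used, record instead an independent trial with success probability $p$.

By (3), each trial succeeds with conditional probability $(1\pm O(\varepsilon))p$. We can therefore couple the trials between two sequences of independent trials, with probabilities $(1-O(\varepsilon))p$ and $\min\{1,(1+O(\varepsilon))p\}$. For either sequence, the sum has at most $m$ independent terms bounded by $p^{-\Delta}$, and has mean $(1\pm O(\varepsilon))|X_j|$. Hoeffding's inequality and a union bound finish the proof. ∎

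In the second layer, all loads are at most 1 by (2) alone. In the other rounds, Claim 5.1 puts the loads between $(|X_j|-\eta m)/|V_j|$ and 1. So with overwhelming probability the algorithm does not fail.

Put $\omega_j=1$ in the second layer, and $\omega_j=1-(|X_j|-\eta m)/|V_j|$ otherwise. When the estimate of the claim holds for $X_j$, each host in $V_j$ is left unused with conditional probability at most $\omega_j$. Summing over the blocks of colour $c$ outside $B$ gives

$$\sum_j\omega_j|V_j|=O(\eta n_c).\tag{4}$$

**Embedding the buffers.** Fix a colour $c$. Let $W$ be its set of unused hosts, so that $|W|=N:=N_c$. Let $b$ be the degree of the vertices in $B_c$, and put $d=p^b$. Join $x\in B_c$ to $v\in W$ if $\varphi(N(x))\subseteq N_G(v)$.

**Claim 5.2.** If the event of Claim 5.1 holds, this bipartite graph has a fractional perfect matching with all weights at most $4/(dN)$.

*Proof.* All degrees are at least $0.99dN$, by (2) on the side $B_c$ and by Claim 5.1 on the side $W$. Let $A\subseteq B_c$ and $U\subseteq W$. Write $U_1=U\cap V_c^{\rm buf}$ and $U_2=U\setminus U_1$, so that $|U_2|\le2\eta n_c$. Buffer vertices have disjoint neighbourhoods, so (2) and the Cauchy–Schwarz inequality give

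$$e(A,U_1)^2\le|U_1|\big(2dN|A|+1.01d^2N|A|^2\big),$$
$$e(A,U_2)^2\le|U_2|\big(2dn_c|A|+2d^2n_c|A|^2\big).$$

Since $\eta\ll\mu$, it follows that

$$e(A,U)\le0.73\,dN\max(|A|,|U|)\qquad\text{whenever }\min(|A|,|U|)\le N/2.\tag{5}$$

By the max-flow min-cut theorem, it suffices to show that $e(A,U)\ge\frac{dN}4(|A|+|U|-N)$ whenever $|A|+|U|>N$. Suppose that $|A|\le|U|$. Then $|W\setminus U|<\min(|A|,N/2)$, so (5) gives $e(A,U)\ge(0.99-0.73)dN|A|$, which is enough. The other case is symmetric. ∎

We embed each buffer by a random perfect matching with these edge probabilities. This proves Lemma 3.2(a). For (b) we condition on the event of Claim 5.1, which changes all probabilities by only $n^{-\omega(1)}$.

### 5.2 Steering the edge probabilities

Averaging over the partition, a vertex outside $P\cup B$ is mapped to a given host with probability $O(p^{-\Delta}/n)$. This gives (EMB2).

Two vertices of $F-P$ with a common neighbour are embedded in different rounds. Conditional on the past, the later one lands on a given host with probability $O(p^{-\Delta}/m)$. The preimage of the other host leaves only $O(1)$ choices for this later vertex. This gives (EMB3).

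The hosts of each colour form a uniformly random set, and they receive exactly the vertices of that colour. A host of $G'$ receives a vertex from $N(P)$, or from a degree class that was added to the largest colour, with probability $O(p^{-\Delta}n^{-2\tau})$. Hence

$$\mathbb E\deg_{\varphi(F-P)}(v)=2e(F)/n\pm O(n^{-3\tau/2})\qquad\text{for all }v\in V(G').\tag{6}$$

These three estimates also hold with the modified weights. We next estimate edge probabilities to constant accuracy.

**Claim 5.3.** Without the modification, each edge of $G'$ is used with probability $(1\pm O(\mu))e(F)/e(G)$.

*Proof.* Fix $uv\in E(G')$ and an edge $xy$ of $F-P$, with $x$ embedded before $y$. We estimate the probability that $\varphi(x)=u$ and $\varphi(y)=v$.

First suppose that $x,y\notin N(P)\cup B$. Let $x\in X_i$ and $y\in X_j$, and fix a partition with $u\in V_i$ and $v\in V_j$. We need $N^-(x)$ to land in $N_G(u)$ and $N^-(y)\setminus\{x\}$ to land in $N_G(v)$, and we need $x$ and $y$ to choose $u$ and $v$. All vertices involved lie in different blocks. Multiplying conditional probabilities, using (2) and (3), gives

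$$(1\pm O(\varepsilon))\frac{p^{|N^-(x)|+|N^-(y)|-1}}{p^{|N^-(x)|}|V_i|\cdot p^{|N^-(y)|}|V_j|}.$$

Averaging over the partition gives $(1\pm O(\varepsilon))/(pn^2)$.

Next let $y\in B_c$, and again fix a partition with $u\in V_i$. We need $\varphi(x)=u$, we need the other $b-1$ neighbours of $y$ to land in $N_G(v)$, and we need $v$ to stay unused. The same calculation bounds the probability of this by $O(p^{b-1}/|V_i|)$. If $v\in V_j$, we gain a further factor $\omega_j$, unless $X_j$ is one of the $O(1)$ blocks already involved. By (4) and Claim 5.2, averaging gives at most

$$\frac4{p^bN_c}\cdot O\Big(\frac{p^{b-1}}n\Big)\cdot\frac{N_c+O(\eta n_c)+O(p^{-\Delta}m)}n=O\Big(\frac1{pn^2}\Big).$$

There are $O(\mu n)$ such edges $xy$.

Finally, each of the $O(|P|)$ edges meeting $N(P)$ contributes $O(p^{-2\Delta}/n^2)$. Summing over all edges and both orders of $u,v$ proves the claim, since $e(G)=(1\pm\varepsilon)pn^2/2$. ∎

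To remove the error, we bias the weights towards exchanging the images of pairs of steering vertices. Let $J,J'$ be graphs on $r$ vertices. Let $\Theta$ be their disjoint union together with two non-adjacent vertices joined to all of it. For an embedding $\chi=(v,v',T,T')$ of $\Theta$ in $G'$, write

$$\partial\chi=vT-v'T-vT'+v'T',$$

where $vT$ is the star joining $v$ to $T$.

**Claim 5.4.** For every neutral $f\colon E(G')\to[-\delta,\delta]$ there are numbers $\xi(\chi)=O(\delta)$ such that, for a uniformly random embedding $\chi$, we have in every coordinate

$$\mathbb E[\xi(\chi)\,\partial\chi]=\frac{f\pm O(\varepsilon)}{pn^2}.$$

*Proof.* Take a gate with inputs $v_1,v_2$ and outputs $a_1,a_2$, and a gate with inputs $v_2,v_3$ and outputs $a_3,a_2$. Give each its own $r$-grid. In each gate, join both inputs to all points and both outputs. Put a copy of $J$ on each line $\Lambda(j,1)$ and a copy of $J'$ on each line $\Lambda(j,2)$. Call the resulting graph $\Theta^*$.

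In either gate, the inputs and the lines $\Lambda(j,1),\Lambda(j,2)$ induce a copy of $\Theta$. By (GR1), the vectors $\partial$ of these $4r$ copies sum to the alternating hexagon

$$h=v_1a_1-v_2a_1+v_2a_3-v_3a_3+v_3a_2-v_1a_2.$$

Let $\Phi$ be a uniformly random embedding of $\Theta^*$ in $G'$. For any set $U$ of at most $2r+2$ vertices, $\Phi|_U$ is uniform on the embeddings of $\Theta^*[U]$ up to a factor $1\pm O(\varepsilon)$. Indeed, extend such an embedding first to the remaining inputs and outputs, and then to the points. Each vertex has at most $D$ earlier neighbours, so typicality determines the number of extensions up to this factor.

Let $\chi_1,\dots,\chi_{4r}$ be the restrictions of $\Phi$ to the copies of $\Theta$, and let $s$ be the number of embeddings of $\Theta$. Define

$$\xi(\chi)=\frac s2\sum_i\mathbb E\big[f(\Phi(v_1a_1))\,\mathbf 1[\chi_i=\chi]\big].$$

Then $\xi=O(\delta)$, and $\mathbb E[\xi(\chi)\partial\chi]=\frac12\mathbb E[f(\Phi(v_1a_1))\,\Phi(h)]$. The term $v_1a_1$ of $h$ contributes $(f\pm O(\varepsilon))/(pn^2)$.

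For any other edge $e$ of $h$, take $U=e\cup\{v_1,a_1\}$. One of $v_1,a_1$ lies outside $e$ and has the other as its only neighbour in $U$. If we fix the other images and sum $f(\Phi(v_1a_1))$ over the image of this vertex, neutrality gives zero, apart from at most two terms excluded by injectivity. So $e$ contributes $O(\varepsilon/(pn^2))$ to each coordinate. ∎

**The modification.** Fix $f$ as in Claim 5.4, and put $\lambda=2pn^2e(F)/(|Z|e(G))=O(1)$. Consider a round for a block $X_j\subseteq Z$ in which all loads are at most 1.

Order each pair $z,z'$ of vertices of $X_j$ arbitrarily, and take $\xi$ from Claim 5.4 for $J=F[N(z)]$ and $J'=F[N(z')]$. Consider every ordered pair $v,v'\in V_j$ for which $\chi=(v,v',\varphi(N(z)),\varphi(N(z')))$ is an embedding of $\Theta$. Add

$$\frac{\lambda\,\xi(\chi)}{p^{4r}m^3}$$

to $w(z,v)$ and $w(z',v')$, and subtract it from $w(z,v')$ and $w(z',v)$.

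This preserves all sums. Since loads are at most 1, each host is a candidate for at most $2p^rm$ vertices of $X_j$. Two vertices have at most $2p^{2r}m$ common candidates. So each nonzero weight changes by $O(\delta/(p^rm))$, which is less than half of it.

The $2r$ neighbours of $z$ and $z'$ lie in different blocks of the first layer, and their earlier neighbours are among themselves. Hence a given $\chi$ arises for $z,z'$ with probability

$$(1\pm O(\eta))\frac{m^2}{n^{2r+2}p^{e(J)+e(J')}}=(1\pm O(\eta))\frac{p^{4r}m^2}s,$$

with $s$ as in the last proof. Also $\mathbb E|\partial\chi|=O(1/(pn^2))$ in each coordinate. By Claim 5.4, this pair therefore changes the vector of edge probabilities by $\lambda(f\pm O(\eta))/(mpn^2)$.

The blocks in $Z$ have average size $(1-o(1))m$, so there are $(1-o(1))|Z|m/2$ pairs. Let $k_f$ be the resulting vector of edge probabilities on $G'$, multiplied by $e(G)/e(F)$. Together with Claim 5.3, we obtain

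$$k_f=1+f\pm O(\mu).\tag{7}$$

**Proof of (EMB1).** By (6) and the assumption on the degrees of $G$, the vector $k_f-1-f$ has a sum $y_u=O(n^{-3\tau/2}pn)$ at each host $u$. For every $u$, subtract from it $y_u/2$ times the average of $uv+uw-vw$ over the triangles $uvw$ of $G'$ at $u$. The result is neutral. By typicality, each coordinate changes by $O(n^{-3\tau/2})$ in total. Hence

$$k_f=1+f-f'\pm O(n^{-3\tau/2})$$

for some neutral $f'$, and $\|f'\|_\infty\le\delta$ by (7).

Set $f_0=0$ and $f_{i+1}=f_i'$. Run the algorithm with $f_i$, where $i$ is uniform in $\{0,\dots,n-1\}$. The sum telescopes, so the average of the $k_{f_i}$ is $1\pm O(n^{-3\tau/2})$. This proves (EMB1), and with it Lemma 3.2. ∎

### 5.3 Proof of the packing lemma

We use the standard device of deleting extra edges at random to equalise their survival probabilities. Put

$$\pi_i=1-(1+2n^{-\tau})\frac{\sum_{j\le i}e(F_j)}{e(G_0)}\ge\frac\gamma2,\qquad\theta_i=1-\frac{\pi_i}{\pi_{i-1}}=O\Big(\frac1{\pi_{i-1}n}\Big).$$

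We construct $G_0\supseteq G_1\supseteq\dots\supseteq G_s$, and stop if the following ever fails:

$$|N^*_{G_i}(S)|=\pi_i^{|S|}|N^*_{G_0}(S)|\pm n^{1-3\tau}\qquad\text{for all }1\le|S|\le D.\tag{8}$$

If (8) holds for $G_{i-1}$, then Lemma 3.2(b) applies with $p=\pi_{i-1}$. Extend $\psi_i$ accordingly and delete the used edges. By (EMB1), each edge avoiding $\psi_i(P_i)$ is used with probability between $(1-4n^{-\tau})\theta_i$ and $\theta_i$. In addition, *discard* each such edge independently, with the probability that makes its survival probability exactly $1-\theta_i$. This defines $G_i$.

In each step, the expected number of edges discarded at a host is $O(n^{-\tau})$. We condition on at most $\log^2n$ being discarded at each host, which has overwhelming probability.

Fix $S$ and write $y_i=|N^*_{G_i}(S)|$. Suppose first that $S$ avoids $\psi_i(P_i)$. Apply inclusion–exclusion to the edges from $S$ to each common neighbour. By (EMB3), pairs of used edges contribute $O(n^{-1/4})$ in total. By (EMB2), the common neighbours in $\psi_i(P_i)$ contribute an error of $O(n^{-7\tau/2})$. Thus

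$$\mathbb E[y_i\mid\text{earlier steps}]=(1-\theta_i)^{|S|}y_{i-1}\pm O(n^{-7\tau/2}).$$

In the at most $Dn^{1-4\tau}$ steps in which $S$ meets $\psi_i(P_i)$, the same holds with error $O(1)$.

Unrolling this recursion expresses $y_i-\pi_i^{|S|}y_0$ as a sum of these errors and of martingale differences of size $O(\log^2n)$, with deterministic coefficients in $[0,1]$. There are $O(n)$ steps. So Azuma's inequality shows that (8) holds throughout with overwhelming probability. It also shows that $O(n^{1-\tau})$ edges are discarded at each host in total. The unused edges therefore have maximum degree at most $\pi_sn+O(n^{1-\tau})\le2\gamma n$. ∎

## 6 Proof of the network lemma

An *alternating four-cycle* is a vector $vb-va+v'a-v'b$, where $v,v',a,b$ are distinct. We first show that one sparse list of these generates every change we might need.

**Lemma 6.1 (Four-cycle lemma).** Let $R$ be a graph on $V$ with maximum degree at most $K$, where $K\ge\sqrt n$. There is a list $\mathcal Q$ of alternating four-cycles, with each host in $O(K\log^4n)$ of them, such that every neutral $z\colon E(R)\to\{0,\pm1\}$ is the sum of a sublist of $\mathcal Q$.

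*Proof.* Identify $V$ with $\mathbb Z_n$, and assume that $K$ is an integer. For $v\notin\{a,b\}$, write $[v;a,b]=vb-va$. We regard flows as antisymmetric functions on ordered pairs, and ignore arcs from a vertex to itself.

A neutral $z$ splits into closed trails whose edges alternate in sign. Direct the edges of each trail from its even positions to its odd positions. This gives a matrix $\tilde z$ with entries in $\{0,\pm1\}$, with zero row and column sums, and with $z(vb)=\tilde z(v,b)+\tilde z(b,v)$. Consequently

$$z=\sum_{v,b}\tilde z(v,b)\,[v;v+1,b],$$

and sending $\tilde z(v,b)$ units along each arc $(v+1,b)$ gives a circulation $\phi_z$. Let $\mathcal A$ be the list of arcs $(v+1,b)$ over all ordered pairs with $vb\in E(R)$. Each host is an end of at most $2K$ of these arcs.

We now find a list of short closed walks that generates every $\phi_z$. Regard $V$ as a subset of the cube $\{0,1\}^k$, where $k=\lceil\log_2n\rceil$. Following Valiant [18], route each arc of $\mathcal A$ through an independent random vertex of the cube. We walk from each end of the arc to that vertex by correcting the coordinates in order.

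Summed over all starting vertices, the probability that such a walk uses a given cube edge is 1. So each cube edge is used at most $2K$ times in expectation, and we can fix routes that use each edge at most $4K$ times. Then $\phi_z$ is a sum of closed walks, each formed by an arc and its route, plus an integer circulation on the cube that is bounded by $4K$.

**Claim 6.2.** An integer circulation on the cube that is bounded by an integer $K'$ is an integer combination of the boundaries of two-dimensional faces, with coefficients at most $2K'$ in absolute value.

*Proof.* Use induction on the dimension. Let $\phi_0,\phi_1$ be the restrictions to two opposite facets, which we identify. Then $\phi_0+\phi_1$ is a circulation, so the edges on which it is odd form a graph with even degrees. Let $o$ be the unit circulation given by an Eulerian orientation of this graph. The flows $\phi^\pm=(\phi_0+\phi_1\pm o)/2$ are integer circulations bounded by $K'$.

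For each edge $e$ of the facet, subtract $\phi_0(e)-\phi^+(e)$ times the face joining the two copies of $e$. This leaves $\phi^+$ and $\phi^-$ on the two facets and, by conservation, no flow between them. Apply induction to both facets. No face is used twice. ∎

Let $\mathcal W$ contain each closed walk formed by an arc and its route, in both directions, and $8K$ copies of each face in both directions. Project these walks to $V$ by a map which fixes $V$ and has fibres of size at most 2. Then every $\phi_z$ is the sum of a sublist of $\mathcal W$. Each walk has length at most $2k+1$, and each host is visited $O(Kk^2)$ times.

For each pair $ab$, choose $h(ab)\in\{a+1,a+2,b+1,b+2\}\setminus\{a,b\}$. For each $W\in\mathcal W$, choose a host $h(W)$ not on $W$ among the $2k+1$ successors of its first vertex. Let $\mathcal Q$ consist of the nonzero vectors among the following:

- $\pm\big([v;v+1,b]-[h(\{v+1,b\});v+1,b]\big)$ for each arc $(v+1,b)$ of $\mathcal A$;
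- $[h(ab);a,b]-[h(W);a,b]$ for each step $(a,b)$ of each $W\in\mathcal W$.

These are alternating four-cycles, and each host lies in $O(Kk^4)$ of them.

After subtracting vectors of the first type, $z$ becomes the image of $\phi_z$ under the linear map $(a,b)\mapsto[h(ab);a,b]$. The vectors $[h(W);a,b]$ sum to zero around $W$. So the image of each walk $W$ is the sum of its vectors of the second type, and the lemma follows. ∎

*Proof of Lemma 3.4.* We first work with multigraphs. A *cell* will be a small bipartite multigraph, from which we shall select a perfect matching.

For each $Q\in\mathcal Q$, create a cell consisting of new parallel copies of its four edges. For each pair $e$ of hosts, let $P_e$ consist of all these copies of $e$, together with $e$ itself if $e\in E(R)$.

Given $L$ as in (NET2), write $L-L_0$ as the sum of a sublist $\mathcal Q'$. Select the positive matching in the cells of $\mathcal Q'$ and the negative matching in the others. Compared with selecting every negative matching, the number of selected copies of $e$ changes by $L(e)-L_0(e)$. Let $U_e\subseteq P_e$ consist of the unselected copies, together with $e$ if $e\in E(L)$. It follows that $k_e=|U_e|$ does not depend on $L$.

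For each nonempty $P_e$, apply Lemma 2.3 with $3|P_e|\le h=O(|P_e|)$. Identify $P_e$ with a subset of $Z$, keep $h/3-k_e$ further elements of $Z$, and delete the rest of $Z$. Regard these further elements, and the elements of $Y$, as new copies of $e$. Each $i\in I$ defines a cell whose edges are the at most 100 parallel edges corresponding to the neighbours of $i$. By Lemma 2.3, we can select one edge from each of these cells so as to cover exactly $U_e$ and the new copies.

Thus, for every $L$, we can select a perfect matching in each cell so that all copies and all edges of $L$ are covered exactly once, and nothing else is covered. Each copy lies in between 1 and 101 cells.

It remains to remove the parallel edges. Let $f$ be a copy with ends $a,b$. Create a new vertex $u_f$, and a new vertex $w_{f,c}$ for each cell $c$ containing $f$. In the cell $c$, replace $f$ by the path $a\,u_f\,w_{f,c}\,b$. Let $A$ be the union of all these paths.

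Each cell is now a simple bipartite graph with equal sides of size at most 101. Make it a gate, with one side as inputs and the other as outputs. Its selected matching becomes a state as follows. Take $au_f$ and $w_{f,c}b$ if $f$ was selected in $c$, and take $u_fw_{f,c}$ otherwise. A selected edge of $R$ is kept.

If $f$ was selected in the cell $c_0$, then the edges on its paths that remain uncovered are $u_fw_{f,c_0}$ and the edges $w_{f,c}b$ with $c\ne c_0$. These form a state of the gate with inputs $w_{f,c}$ and outputs $u_f,b,\dots,b$. Adding this gate for every $f$ gives (NET2). The bound on $|V'|$ and (NET1) follow from Lemma 6.1. ∎

## 7 Proofs of applications

*Proof of Theorem 1.4.* The condition is clearly necessary. Suppose that it holds, and assign the $n$ groups to the $n$ hosts. Each entry comes from a vertex of the padded graph $H$. Joining this vertex to the host of the entry gives a $t$-regular bipartite multigraph. By König's theorem it splits into $t$ perfect matchings, which form a balanced placement of $t$ copies of $H$. Since $t\ge(n-1)/\Delta$, Theorem 1.6 applies with $\mathcal S$ empty. ∎

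*Proof of Theorem 1.1.* Let $t=\binom n2/e(H)\ge C(n-1)/\Delta$. For each positive degree $d$ of $H$, let $N_d\ge t$ be its number of occurrences in $t$ copies of $H$. Then $\sum_ddN_d=n(n-1)$.

By (1) there is an integer vector $x^0$ with $\sum_ddx^0_d=n-1$. The vector $N-nx^0$ lies in the lattice of integer vectors $x$ with $\sum_ddx_d=0$, which has a basis bounded in terms of $\Delta$. Write $N-nx^0$ in this basis, and split each coefficient into $n$ integers differing by at most 1. Adding $x^0$ to each part gives integer vectors $x(v)$, for $v\in V$, with

$$\sum_vx(v)=N,\qquad\sum_ddx_d(v)=n-1,\qquad x_d(v)=N_d/n\pm O(1).$$

For large $C$ these vectors are nonnegative. Put $x_d(v)$ entries equal to $d$ in group $v$. Each group has at most $n-1\le t$ positive entries, so we can fill it with zeros and apply Theorem 1.4. ∎

*Proof of Theorem 1.2.* The graph has at most $2m$ vertices, and $t=n=2m+1$. Let each group be one copy of the padded degree sequence. Its sum is $2m=n-1$, so Theorem 1.4 applies. ∎

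*Proof of Theorem 1.3.* Let $\mathcal S$ be given by Theorem 1.6. List its members first, in increasing order of size, followed by the other graphs. Lay the unpadded vertex sets consecutively around $\mathbb Z_n$. Every host is covered $(n-1)/r$ times, so this gives a balanced placement.

The members of $\mathcal S$ with fewer than $\sqrt n$ vertices are vertex-disjoint. Apply Lemma 2.1 to each other member in turn, with $U_1$ its unpadded vertex set, to make it edge-disjoint from the earlier ones. The placement remains balanced, so Theorem 1.6 gives the decomposition. ∎

## 8 Concluding remarks

For one graph, Theorem 1.4 gives a purely numerical criterion. For lists, the example after Definition 1.5 shows that degree sums alone cannot decide the question, and Theorem 1.6 leaves a condition on $O(\log n)$ graphs. The logarithm comes only from the first rule for choosing $\mathcal S$, and we do not know whether it is needed.

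**Problem 8.1.** Does Theorem 1.6 hold with $|\mathcal S|$ bounded in terms of $\Delta$ alone?

We have made no attempt to optimise the dependence on $\Delta$.

**Problem 8.2.** Can the constant in Theorem 1.1 be taken polynomial in $\Delta$ when $v(H)$ is large?
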